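\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\title{The arithmetical rank of face rings and subspace arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ara}{ara}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\chara}{char}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
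\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}

\begin{document}

\begin{abstract}
Let $I$ be an ideal of a polynomial ring $S$ in $n$ variables over a field, and
$\ara(I)$ its arithmetical rank. We show that the ring $S/I$ determines $n-\ara(I)$
up to an error of one. We then take $I$ to be a squarefree monomial ideal, the ideal
of the face ring of a simplicial poset, or the ideal of a subspace arrangement. In
characteristic zero, $\ara(I)$ is either $n-h$ or $n-h+1$, where $h$ is the
homotopical depth of the associated poset. The upper bound holds over every field.
In particular, the ideal of any homotopy Cohen--Macaulay complex is generated up to
radical by $\hgt(I)+1$ elements.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a polynomial ring in $n$ variables over a field $K$, $I$ a proper ideal,
and $A:=S/I$. The {\it arithmetical rank} $\ara(I)$ is the least number of elements
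generating $I$ up to radical. A classical purpose of local cohomology is to estimate
this number through the inequality
$$\cd(I):=\max\{\,i \mid H_I^i(S)\ne 0\,\}\le \ara(I).$$
The left side is well understood in the combinatorial setting. For a squarefree
monomial ideal we have $\cd(I)=n-\depth A$ (\cite{L84}). The Lyubeznik numbers, which
always depend only on $A$ (\cite{L93}), are in this case topological invariants
(\cite{AY}). Shibata and Yanagawa \cite{SY} recently extended both results to the face
rings of simplicial posets. In this paper we ask the same two questions about the right
side. Does $n-\ara(I)$ depend only on $A$? Can it be read off from topology when $A$
is a face ring?

For squarefree monomial ideals, the equality $\ara(I)=\cd(I)$ is known in a number of
special families (see, for example, \cite{SV,BT,Ki}). Yan \cite{Ya} showed by \'etale
cohomology that it can fail. Lower bounds of this type are studied further in
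\cite{KW}, and for subspace arrangements in \cite{TV}. The general upper bounds, such as
those of \cite{EE,Gr,KW}, are expressed in terms of the number of variables or the
combinatorics of the generators. We know of no earlier upper bound that stays within a
fixed distance of the true value for all squarefree monomial ideals.

Our first result answers the first question up to one, for arbitrary ideals.

\medskip
\noindent{\bf Theorem~\ref{intrinsic}.}
{\it For every finitely generated $K$-algebra $A\neq 0$ there is an integer
$\delta(A)$ such that, for every presentation $A\cong S/I$,
$$\dim S-\delta(A)\le \ara(I)\le \dim S-\delta(A)+1.$$}

Let $P$ be a finite graded poset with least element $\hat 0$, and let $\Delta(-)$
denote the order complex. The {\it homotopical depth} $h(P)$ is the largest $t$ such that
$$\Delta(P_{>x}) \text{ is $(t-\rank x-2)$-connected for all } x\in P.$$
For the face poset of a simplicial complex, $\Delta(P_{>x})$ is homeomorphic to the
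link of $x$. So this is Hochster's formula for the depth, with homotopy groups in place
of homology groups. In \S 8 we define {\it cell arrangements} of type $P$. They include
the spectra of Stanley--Reisner rings, the spectra of face rings of simplicial posets,
and all unions of finitely many linear subspaces.

\medskip
\noindent{\bf Theorem~\ref{main}.}
{\it If $V(I)\subset\Af^n$ is a cell arrangement of type $P$, then
$\ara(I)\le n-h(P)+1$. If $\chara(K)=0$, then
$$n-h(P)\le \ara(I)\le n-h(P)+1.$$}

There is no restriction on the height or on the generators of $I$. For instance, all
pure shellable or constructible complexes, and all PL spheres and balls, satisfy
$\ara(I)\le\hgt(I)+1$ over every field (Corollary~\ref{HCM}). For Stanley--Reisner
ideals, $n-\ara(I)$ is a PL invariant up to one. Unlike the Lyubeznik numbers, it is far
from being a topological invariant (Example~\ref{sphere}).

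We do not determine which of the two values occurs. Also, our equations are not
homogeneous in general.

The proofs use the least number $a(I)$ of elements $f_i\in I$ for which
$V(f_1,\ldots,f_{a(I)})\setminus V(I)$ is affine. It is a relative of the affine
stratification number of \cite{RV} and of the coregular sequences of \cite{HP}. In \S 3
we show that $a(I)$ determines $\ara(I)$ up to one. The technical core is
Proposition~\ref{key}, which allows us to prescribe the $f_i$ along closed subsets. It
implies that $\delta(A):=n-1-a(I)$ is intrinsic (\S 5) and satisfies an analogue of the
depth lemma (\S 6). Since these statements have no error term, they can be applied as
often as we like. In \S 7 we use them to attach and remove cells along a null-homotopy.
The intermediate objects are simplicial posets, even if one is only interested in
monomial ideals.

\section{Preliminaries}

Throughout, $K$ is an arbitrary field. Unless otherwise stated, rings are finitely
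generated $K$-algebras.

Let $I$ be an ideal of a ring $R$. We call an $R$-algebra $R'$, or the scheme
$Y=\Spec R'$, {\it $I$-affine} if $Y\setminus V(IR')$ is affine (possibly empty). This
can be checked after extending $K$. Let $Y'\to Y$ be a morphism of affine $R$-schemes.
If $Y$ is $I$-affine, so is $Y'$. The converse holds if $Y'\to Y$ is finite and
surjective, by Chevalley's theorem \cite[6.7.1]{EGA}. Hence we may speak of $I$-affine
closed subsets, and a finite union of such subsets is $I$-affine.

\begin{dfn}
For an affine $R$-scheme $Y=\Spec R'$, let $a(I,Y)$ be the least $q\ge 0$ such that
$V(f_1,\ldots,f_q)\subset Y$ is $I$-affine for some $f_i\in\sqrt{IR'}$. We also write
$a(I,R')$, and set $a(I):=a(I,R)$.
\end{dfn}

If $Y$ is a closed subset of a principal open set $D(m)\subset\Spec R$, the $f_i$ can
be taken from $I$. For a morphism $Y'\to Y$ we have $a(I,Y')\le a(I,Y)$. We may always
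replace $I$ by its radical, and often do so without mention.

A finite poset $P$ with $\hat 0$ is {\it simplicial} if every interval $[\hat 0,x]$ is
boolean. Its face ring $A_P$ (\cite{St}) is reduced, and is generated by elements $t_x$
for $x\ne\hat 0$. It is the inverse limit of the polynomial rings
$K[t_y\mid y\le x,\ \rank y=1]$ over $x\in P$. Here $t_z$ maps to the product of the
variables below $z$ if $z\le x$, and to $0$ otherwise (see \cite{LP}). For $x\ne\hat 0$,
consider the simplicial posets $\lk x:=P_{\ge x}$ and $P-x:=P\setminus P_{\ge x}$. Then
\begin{equation}\label{local}
(A_P/(t_x))_{\rm red}\cong A_{P-x},\qquad
(A_P)_{t_x}\cong A_{\lk x}[z_1^{\pm1},\ldots,z_{\rank x}^{\pm1}],
\end{equation}
the latter because localization commutes with finite limits. We identify a simplicial
complex $\Delta$ with its face poset, so $A_\Delta$ is the Stanley--Reisner ring
$K[\Delta]$.

A space is $(-1)$-connected if it is non-empty, and every space is $k$-connected for
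$k\le -2$. For a face $\sigma$ of $\Delta$ with $|\sigma|$ vertices, the definition
gives $h(\lk\sigma)\ge h(\Delta)-|\sigma|$.

\begin{exmp}
Let $\Delta$ be the triangulation of the real projective plane with six vertices. Then
$h(\Delta)=2$, while $\depth K[\Delta]=3$ if $\chara(K)\ne2$. In this case the
arithmetical rank is $4=6-h(\Delta)$ by \cite{Ya}.
\end{exmp}

\section{Ideals with affine complement}

If $R$ is $I$-affine, then $\ara(I)$ can exceed $1$ (see \cite{He}). We need the
following bound.

\begin{prop}\label{two}
If $R$ is $I$-affine, then $\ara(I)\le 2$.
\end{prop}

\begin{proof}
Write $\Spec R\setminus V(I)=\Spec B$. Call a column in $B^{\oplus 2}$ {\it good} if it
is the image of a unimodular column under a $K$-algebra map from a polynomial ring. We
show that some column with entries in $I$ is good in $B^{\oplus2}$. Its entries then
generate $I$ up to radical. We use induction on the number of generators of $I$. If
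$I=0$, then $B=0$.

Let $m$ be one of the generators. The induction hypothesis for $R/(m)$ gives
$f=(f_1,f_2)\in I^{\oplus2}$, a matrix $G\in SL_2(K[T_1,\ldots,T_k])$ and
$\tau\in B^{\oplus k}$ with $f\equiv G(\tau)e_1 \pmod{mB}$. We may assume $G(0)=1$.
Indeed, write $G(0)^{-1}$ as a product of elementary matrices, and multiply their
off-diagonal entries by $1-T_0$ to get a matrix $E(T_0)$. Then replace $G$ by $E(T_0)G$,
and send $T_0$ to $1$. Since $(f_1,f_2,m)B=B$, we may also assume that the entries of
$\tau$ lie in $(f_1,f_2)B$. Set $(w,p):=G(\tau)^{-1}f$. For suitable $c\in B$ and
$\tau',\tau''\in B^{\oplus k}$ we have
\begin{equation}\label{universal}
w=1-cm,\qquad f=G(w\tau'+p\tau'')\cdot(w,p).
\end{equation}
Choose $N\ge2$ such that $wI^N\subset B$ lies in the image of $I$.

Now let $\Lambda$ be the polynomial ring in the {\it variables} $c,m,p,\tau',\tau''$,
with its natural map to $B$. Define $w$ and $f$ over $\Lambda$ by \eqref{universal}.
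Then $f_1,f_2$ generate the ideal $(w,p)$, and they are congruent to $w,p$ modulo its
square. Set
$$F:=(f_1^N+m^Nf_2,\ f_2^N),$$
so that $V(F)=V(w,p)$. We have $\Lambda_m=D[w,p]$ with $D:=K[m^{\pm1},\tau',\tau'']$.
The linear term of $F_1$ is $m^Np$. Hence $D[[w,p]]/(F_1)=D[[w]]$, and in this ring
$F_2=(-f_1^N/m^N)^N$ is a unit multiple of $w^{N^2}$. As
$\Lambda_m/(F)=D[[w,p]]/(F)$, there is $b\in\Lambda_m^{\oplus2}$ with
$$\det(F,b)=F_1b_2-F_2b_1=w^{N^2},$$
and the constant term of $b_1$ is a unit of $D$.

Modulo $w$, we can write $F=pF'$ with $F'\in D[p]^{\oplus2}$. The column $F'$ is
unimodular, since $F_1'(0)=m^N$ and $F$ has no zero with $p\ne0$. From $\det(F',b)=0$
we get $b=eF'$ for some $e\in D[p]$, and $e(0)$ is a unit. After subtracting a multiple
of $F$ from $b$, we have $e=e(0)$. Then $b$ is unimodular modulo $w$.

For large $L$, set $H:=wF+m^Lb\in\Lambda^{\oplus 2}$. Where $m=0$, we have $w=1$ and
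$H=F\ne0$. Where $mw\ne0$, we have $\det(H,b)\ne 0$. Where $w=0$, we have $H=m^Lb\ne0$.
So $H$ is unimodular. For large $L$, the images of its entries in $B$ come from $I$, by
the choice of $N$.
\end{proof}

\begin{cor}\label{a-ara}
If $I$ is not nilpotent, then $a(I)+1\le\ara(I)\le a(I)+2$.
\end{cor}

\begin{proof}
If $V(I)=V(f_1,\ldots,f_r)$, then $V(f_1,\ldots,f_{r-1})$ is $I$-affine. For the second
inequality, apply Proposition~\ref{two} to an $I$-affine ring $R/(f_1,\ldots,f_{a(I)})$.
\end{proof}

\section{Perturbation of equations}

The results of this section that are used later are Lemmas~\ref{tube} and~\ref{shift}
and Proposition~\ref{key}. Their proofs construct elements by explicit formulas over
$K$, and affineness can be checked over the algebraic closure. So in this section we
assume that $K$ is algebraically closed.

Fix generators $F=(F_1,\ldots,F_s)$ of $I\subset R$. A {\it probe} is a homomorphism
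$R\to O$ to a discrete valuation ring with $0\ne IO\ne O$. Let $v$ be its valuation. It
is a {\it curve probe} if the residue field of $O$ is the function field of a smooth
projective curve $\Gamma$ over $K$, and the image of $R$ in $K(\Gamma)$ is $K$.

A {\it tuple} is a finite family $G=(G_i)$ in $R$ with $V(G)\subset V(I)$. We write
$G^k:=(G_i^k)$ and $v(G):=\min v(G_i)$. At a curve probe, divide $G$ by an element of
value $v(G)$ and reduce. This gives a non-zero vector $\bar G$ over $K(\Gamma)$. Set
$$\ord_x\bar G:=\min_i\ord_x\bar G_i,\qquad d(G):=-\sum_{x\in\Gamma}\ord_x\bar G .$$
Thus $d(G)\ge0$ is the degree of the map from $\Gamma$ to projective space given by
$\bar G$. Both $v$ and $d$ are additive for the product $GH:=(G_iH_j)$. If
$v(G)\le v(H)$, then $d(G\cup H)\ge d(G)$, with equality if $v(G)<v(H)$.

A {\it model function} is a formal sum $\varphi=\sum c_G[G]$ of tuples with rational
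coefficients. Its value at a probe is $\sum c_Gv(G)$, and at a curve probe we set
$\partial\varphi:=-\sum c_Gd(G)$. We identify two model functions if these numbers always
agree. Any two can then be written as $\varphi=([G]-[H])/k$ and $\varphi'=([G']-[H'])/k$.
The model function
$$\max(\varphi,\varphi'):=([GG']-[HG'\cup H'G])/k$$
takes the larger of the two values, and
\begin{equation}\label{max}
\partial\max(\varphi,\varphi')\ge\partial\varphi
\quad\text{at every curve probe where }\varphi\ge\varphi'.
\end{equation}
Set $\rho:=[F]$, which is positive at every probe. The next two lemmas are forms of the
relation between affine open sets and ample divisors (cf.\ \cite{Go}).

\begin{lem}\label{criterion}
Assume that a model function $\varphi$ satisfies $\varphi>0$ at all probes and
$\partial\varphi\ge0$ at all curve probes. Then $R$ is $I$-affine.
\end{lem}

\begin{proof}
By Chevalley's theorem we may assume that $R$ is a normal domain and $I\ne0$. We may
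also assume $\varphi=[G]-[H]$. Let $Y\to\Spec R$ be the normalized blow-up of $(FGH)$.
It is an isomorphism over $U:=\Spec R\setminus V(I)$. Let $E_F,E_G,E_H$ be the divisors
of the three tuples, and $E$ their sum. Then $-E$ is ample, and $E$ has support
$Y\setminus U$.

The divisor $D:=E_G-E_H$ has positive coefficient along each component of $E$, because
these components define probes. Let $\Gamma_0\subset Y$ be a complete irreducible curve.
Choose an irreducible surface containing $\Gamma_0$ and meeting $U$. A curve over
$\Gamma_0$ in its normalization defines a curve probe, at which $\partial\varphi$ is a
positive multiple of $D\cdot\Gamma_0$. Hence $D$ is nef on all closed fibers. So $kD-E$
is ample for $k\ge0$ (\cite[1.4.10, 1.2.17]{La}). For large $k$ it is effective with
support $Y\setminus U$. Therefore $U$ is affine.
\end{proof}

\begin{lem}\label{exhaustion}
Assume that $V(\fa)$ is $I$-affine. There are integers $c_0,C\ge1$ and a model function
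$\eta$ with the following properties, where $\partial$ refers to curve probes.
\begin{enumerate}
\item $\eta\le C\rho$ and $\partial\eta\ge-Cd(F)$ everywhere.
\item $\eta\ge2\rho$ and $\partial\eta\ge2d(F)$ wherever $v(\fa)\ge c_0\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
On the affine scheme $Z:=\Spec(R/\fa)\setminus V(I)$ there are functions $u_j$ with
$\sum_j F_ju_j=1$. For some $k\ge1$, each $F_l^ku_j$ is the restriction of an element
$B_{lj}\in R$. Together with $B_{l0}:=F_l^k$, these form a tuple $B$. The elements
$$F_l^k-\sum_{j\ge1}F_jB_{lj}\qquad\text{and}\qquad F_l^kB_{l'j}-F_{l'}^kB_{lj}$$
vanish on $Z$, so some power $I^e$ multiplies them into $\fa$. Set $c_0:=e+2k+1$. If
$v(\fa)\ge c_0\rho$, these elements have values greater than $2k\rho$. The first family
then gives $v(B)\le(k-1)\rho$. The second shows that $\bar B$ is the product of
$\bar F^k$ with a non-zero vector, so $d(B)\ge kd(F)$. Now take $C:=4k-2$ and
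$\eta:=C[F]-4[B]$.
\end{proof}

\begin{lem}\label{tube}
Assume that $V(\fa)$ is $I$-affine. There is $c\ge1$ such that every $R$-algebra $R'$
with $\fa^NR'\subset I^{cN}R'$ for some $N\ge1$ is $I$-affine.
\end{lem}

\begin{proof}
Take $c=c_0$. Every probe of $R'$ satisfies $v(\fa)\ge c_0\rho$, so
Lemma~\ref{criterion} applies to $\eta$.
\end{proof}

\begin{lem}\label{shift}
Let $\tau,m\in R$. If $V(\tau)$ and $D(m)$ are $I$-affine, then so is $V(\tau-m^L)$ for
all large $L$.
\end{lem}

\begin{proof}
Set $U:=\Spec R\setminus V(I)$. Since $U\cap D(m)$ is affine, there are $e\ge1$ and
$u_j\in\Gamma(U,\mathcal O)$ with $m^e=\sum F_ju_j$. Replace $R$ by the subalgebra
$R[u_1,\ldots,u_s]$ of $\Gamma(U,\mathcal O)$. This does not change $U$, and now
$m^e\in I$. Apply Lemma~\ref{tube} to $\fa=(\tau)$.
\end{proof}

\begin{prop}\label{key}
Let $f\in I$, $b\in R$, and let $J$ be an ideal. Assume that $V(f)$ and $V(b,J)$ are
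$I$-affine. Then there is $N_0$ such that, for all $N\ge N_0$ and $k\ge1$, there is
$r\in JI^k$ for which
$$R':=R[\tau^{\pm1}]/((fb)^N+\tau r)$$
is $I$-affine. In particular, $V((fb)^N+r)$ is $I$-affine.
\end{prop}

\begin{proof}
Repeating generators if necessary, we may write $J=(y_1,\ldots,y_s)$. Apply
Lemma~\ref{exhaustion} to $\fa:=f\cdot(b,J)$, and let $\Omega$ be the set of probes of
$R'$ with $v(\fa)\ge c_0\rho$. Set $M:=4c_0C(s+1)$. For $1\le j,l\le s$, choose pairwise
distinct powers $e_{jl}>1$ of $M+1$, and let $N_0$ be the largest one. Given $N$ and $k$,
take $c\ge\max\{k,(N+1)c_0\}$ and set
$$r:=\sum_{j,l}y_jF_l^{ce_{jl}}f^{N-e_{jl}}.$$
At a probe of $R'$ with $v(f)<\infty$, we have
\begin{equation}\label{lacunary}
b^N+\tau\sum_{j,l}y_jt_l^{e_{jl}}=0,\qquad\text{where } t_l:=F_l^c/f.
\end{equation}
Set $\beta:=(b^N,y_1,\ldots,y_s)$ and $L:=2c_0cC$. Define
$$\psi:=[(f)\cup F^c],\qquad \lambda:=[\beta\cup F^L],\qquad
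\chi:=\max\bigl(\psi,\ c\eta-2C(c\rho-\psi)\bigr),$$
$$\varphi_1:=\chi-\frac{\lambda}{2c_0},\qquad \varphi_2:=\frac{\eta}{2C},\qquad
\varphi:=\max(\varphi_1,\varphi_2).$$
We check that $\varphi$ satisfies the assumptions of Lemma~\ref{criterion} on $R'$.

On $\Omega$ we have $\varphi_2>0$. Outside $\Omega$ we have $v(f)<c_0\rho$, and
\eqref{lacunary} gives $Nv(b)\ge(c-c_0)\rho\ge Nc_0\rho$. Hence $v(J)<c_0\rho$ and
$\lambda<c_0\rho$. As $\chi\ge\psi\ge\rho$, we get $\varphi_1>\rho/2\ge\varphi_2$ outside
$\Omega$. Thus $\varphi>0$ everywhere.

Now take a curve probe. If $\varphi_2\ge\varphi_1$, it lies in $\Omega$, and
$\partial\varphi\ge\partial\varphi_2\ge0$ by \eqref{max}. So assume
$\varphi_1>\varphi_2$. It suffices to show $\partial\varphi_1\ge0$. Note that
$-\partial\lambda\ge0$.

\medskip\noindent
{\bf Case 1:} $v(f)<c\rho$. Then $\partial\psi=0$ and
$\partial(c\eta-2C(c\rho-\psi))\ge cCd(F)\ge0$. Hence $\partial\chi\ge0$.

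\medskip\noindent
{\bf Case 2:} $v(f)\ge c\rho$. The probe lies in $\Omega$, so the value of $\chi$ is
$c\eta$, and
\begin{equation}\label{chi}
\partial\chi\ge2c\,d(F)-2C\theta,\qquad\text{where }\theta:=d((f)\cup F^c)-c\,d(F).
\end{equation}
If $v(f)>c\rho$, then $\theta=0$ and we are done. So let $v(f)=c\rho$. The residues
$\bar t_l$ form a non-zero vector $\bar t$, and
$$\theta=\sum_{x\in\Gamma}\max\{0,\mu_x\},\qquad \mu_x:=\ord_x\bar t .$$
Since $\varphi_1>0$, we have $\lambda<2c_0\chi\le L\rho$. Hence $v(\beta)<L\rho$, the
vector $\bar\beta=(\bar\beta_0,\ldots,\bar\beta_s)$ and its degree $d(\beta)$ are
defined, and $-\partial\lambda=d(\beta)$. Reducing \eqref{lacunary}, we get
$$\bar\beta_0+\bar\tau\sum_{j,l}\bar\beta_j\bar t_l^{\,e_{jl}}=0,\qquad
\bar\tau\in K^\times .$$
Not all terms here are zero, because $\bar\beta\ne0$ and $\bar t\ne0$. For the non-zero
entries of these vectors, set
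$$p_j(x):=\ord_x\bar\beta_j-\ord_x\bar\beta\ge0,\qquad
q_l(x):=\ord_x\bar t_l-\mu_x\ge0 .$$
Then $\sum_xp_j(x)=d(\beta)$ and $\sum_xq_l(x)=c\,d(F)$.

Let $\mu_x>0$. Two non-zero terms of the equation have the same order at $x$. Let
$e<e'$ be their exponents, where $\bar\beta_0$ has exponent $0$. With the evident
indices,
$$p_j+e(\mu_x+q_l)=p_{j'}+e'(\mu_x+q_{l'}).$$
So $(e'-e)\mu_x\le p_j+eq_l$. Since $e'-e\ge M\max\{e,1\}$, it follows that
$M\mu_x\le\sum_jp_j(x)+\sum_lq_l(x)$. Summing over $x$, we get
$M\theta\le(s+1)(d(\beta)+c\,d(F))$, that is,
$$2C\theta\le\frac{d(\beta)+c\,d(F)}{2c_0}.$$
Together with \eqref{chi}, this gives $\partial\varphi_1\ge0$.
\end{proof}

\section{Independence of the presentation}

\begin{prop}\label{finite}
If $\Spec R'\to\Spec R$ is finite and surjective, then $a(I,R')=a(I,R)$. In particular,
$a(I,Y_1\cup Y_2)=\max\{a(I,Y_1),a(I,Y_2)\}$ for closed subsets $Y_1,Y_2$.
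\end{prop}

\begin{proof}
We show by induction on $q$ that $a(I,R')\le q$ implies $a(I,R)\le q$. The case $q=0$ is
Chevalley's theorem. Let $q\ge1$. For an $R$-algebra $T$, call $f\in\sqrt{IT}$
{\it leading} if $a(I,T/(f))\le q-1$. Such an element exists if and only if
$a(I,T)\le q$. We first note the following.

\begin{itemize}
\item[$(*)$] If $f\in T$ is leading and $a(I,T/(b,J))\le q-1$, then there is a leading
element $g\equiv(fb)^N\pmod J$ for some $N\ge1$.
\end{itemize}
Indeed, by the induction hypothesis there are $g_2,\ldots,g_q\in IT$ which cut
$V(f)\cup V(b,J)$ down to an $I$-affine set. Apply Proposition~\ref{key} to
$T/(g_2,\ldots,g_q)$.

Assume first that $R$ is a normal domain. We may assume that $R'$ is a domain containing
$R$. Let $f\in R'$ be leading, and let $g\in R$ be the constant term of its minimal
polynomial. Then $g\in\sqrt I$, and $V(f)\to V(g)$ is finite and surjective. So $g$ is
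leading by the induction hypothesis.

In general we may assume that $R$ is reduced, and we use induction on $\dim R$. Let
$\widetilde R$ be the normalization and $\fc$ the conductor. By the previous paragraph,
applied after base change, $\widetilde R$ has a leading element $f$. We are done if
$\widetilde R=R$. Otherwise $\dim R/\fc<\dim R$, so $a(I,R/\fc)\le q$. Set
$\fb:=(f,\fc)\widetilde R\cap R$. Then $V(\fb)$ is the image of $V(f,\fc)$, so
$a(I,R/\fb)\le q-1$. Applying $(*)$ to $R/\fc$ with $b=0$ and $J=\fb/\fc$, we find
$u\in\fb$ which is leading in $R/\fc$. Write $u\equiv fb\pmod\fc$ with
$b\in\widetilde R$. Then $a(I,\widetilde R/(b,\fc))\le a(I,R/(u,\fc))\le q-1$. By $(*)$,
there is a leading element $g$ of $\widetilde R$ with $g\equiv u^N\pmod\fc$. Hence
$g\in R$, and $g$ is leading in $R$ by the induction hypothesis on $q$.
\end{proof}

\begin{prop}\label{cancel}
Let $z$ be a variable and $q\ge0$. If the ideal $I':=(I,z)$ of $R[z]$ satisfies
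$a(I')\le q+1$, then $a(I)\le q$.
\end{prop}

\begin{proof}
Take $f_0,\ldots,f_q\in I'$ such that $V(f_0,\ldots,f_q)$ is $I'$-affine. The set
$V(IR[z])$ is $I'$-affine, since $V(I')$ is cut out in it by $z$. Apply
Proposition~\ref{key} to $R[z]/(f_1,\ldots,f_q)$ and $I'$, with $f=f_0$, $b=0$ and
$J=IR[z]$. It allows us to assume $f_0\in IR[z]$. By Lemma~\ref{tube},
$V(f_0+z^L,f_1,\ldots,f_q)$ is $I'$-affine for large $L$. If also $L>\deg_zf_0$, then
$R':=R[z]/(f_0+z^L)$ is finite and free over $R$, and $\sqrt{I'R'}=\sqrt{IR'}$. Hence
$a(I,R')\le q$, and Proposition~\ref{finite} applies.
\end{proof}

\begin{dfn}
Let $A\ne0$. Choose a presentation $A=S/I$ with $S$ a polynomial ring and $I\ne0$. The
{\it arithmetical depth} of $A$ is
$$\delta(A):=\dim S-1-a(I).$$
\end{dfn}

\begin{thm}\label{intrinsic}
The integer $\delta(A)$ depends only on the $K$-algebra $A_{\rm red}$. For every
presentation $A\cong S/I$, we have
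$$\dim S-\delta(A)\le\ara(I)\le\dim S-\delta(A)+1.$$
\end{thm}

\begin{proof}
Let $I\ne0$, and set $I':=(I,z)\subset S[z]$. Clearly $a(I')\le a(I)+1$. Since
$\hgt I'\ge2$, we have $a(I')\ge1$. So Proposition~\ref{cancel} gives $a(I')=a(I)+1$.
Now take two presentations $S_1/I_1$ and $S_2/I_2$ of $A$. For each $i$, after a change
of variables, the kernel of $S_1\otimes_KS_2\to A$ is obtained from $I_i$ by adjoining
variables. So both presentations give the same $\delta$. Moreover $a(I)=a(\sqrt I)$. The
inequalities follow from Corollary~\ref{a-ara} if $I\ne0$. If $I=0$, the presentation
$S[z]/(z)$ gives $\delta(A)=\dim S$.
\end{proof}

\section{A depth lemma}

\begin{lem}\label{common}
Let $m\in R$, and let $Y_1,Y_2\subset\Spec R$ be closed subsets with $a(I,Y_1)\le q$ and
$a(I,Y_2\cap D(m))\le q$. Then there are $g_1,\ldots,g_q\in I$ such that both
$Y_1\cap V(g_1,\ldots,g_q)$ and $Y_2\cap D(m)\cap V(g_1,\ldots,g_q)$ are $I$-affine.
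\end{lem}

\begin{proof}
We use induction on $q$, the case $q=0$ being trivial. By Proposition~\ref{finite} we
may replace $Y_2$ by $Y_1\cup Y_2$. Choose $f,y\in I$ with
$$a(I,Y_1\cap V(f))\le q-1,\qquad a(I,Y_2\cap V(y)\cap D(m))\le q-1.$$
The induction hypothesis gives $g_2,\ldots,g_q$ for $Y_1\cap V(f)$ and $Y_2\cap V(y)$.
Passing to $R/(g_2,\ldots,g_q)$, we may assume $q=1$.

Since $Y_1\subset Y_2$, the set $Y_1\cap D(m)\cap V(fy)$ is $I$-affine. Let $c$ be the
constant of Lemma~\ref{tube} for the ideal $(fy)$ on $Y_1\cap D(m)$. Fix a large $N$. We
apply Proposition~\ref{key} twice, with $J$ the unit ideal.

First we apply it on $Y_2\cap D(m)$, with $y$ and $f$ in the roles of $f$ and $b$. We
get $r\in I^{cN}$ such that $(fy)^N+\tau r$ defines an $I$-affine subset of
$(Y_2\cap D(m))\times\Spec K[\tau^{\pm1}]$. Here we have cleared the denominator of $r$
by rescaling $\tau$. Let $k\ge cN$ be at least the constant of Lemma~\ref{tube} for this
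equation. Next we apply it on $Y_1$, with $b=y$. We get $r'\in I^k$ such that
$Y_1\cap V((fy)^N+r')$ is $I$-affine. Set
$$g_1:=(fy)^N+r'+m^Lr.$$
By the choice of $k$, the set $Y_2\cap D(m)\cap V(g_1)$ is $I$-affine for every $L$.

Let $Z\subset Y_1\times\Spec K[\tau]$ be defined by $(fy)^N+r'+\tau r$. Then
$Z\cap V(\tau)$ is $I$-affine. On $Z$ we have $(fy)^N\in I^{cN}$, so $Z\cap D(m)$ is
$I$-affine by the choice of $c$. By Lemma~\ref{shift}, the set
$Z\cap V(\tau-m^L)\cong Y_1\cap V(g_1)$ is $I$-affine for large $L$.
\end{proof}

\begin{prop}\label{add-remove}
For $m\in R$ and $I':=(I,m)$, the following hold.
\begin{enumerate}
\item $a(I)\le\max\{a(I'),\,a(I,R_m)\}$.
\item $a(I')\le\max\{a(I),\,a(I,R_m)+1\}$.
\end{enumerate}
\end{prop}

\begin{proof}
In each case let $q$ be the right side.

(1) Take $y_1,\ldots,y_q\in I$ such that $R_m/(y_1,\ldots,y_q)$ is $I$-affine, and let
$k$ be the corresponding constant of Lemma~\ref{tube}. Take $f_1,\ldots,f_q\in I'$ such
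that $V(f_1,\ldots,f_q)$ is $I'$-affine. The set $V(I)$ is $I'$-affine. Apply
Proposition~\ref{key} to each $f_i$ in turn, modulo the others, with $b=0$ and $J=I^k$.
It allows us to assume that all $f_i$ lie in $I^k$. Let $Z$ be defined by the $q$
elements $f_i+m^Ly_i\in I$, with $L$ large. By Lemma~\ref{tube}, $Z$ is $I'$-affine and
$Z\cap D(m)$ is $I$-affine. The inclusion
$Z\setminus V(I)\hookrightarrow Z\setminus V(I')$ is an affine morphism, as we see over
the two open sets $Z\setminus V(I)$ and $Z\cap D(m)$. Hence $Z$ is $I$-affine.

(2) Choose $f\in I$ with $a(I,V(f))\le q-1$. Apply Lemma~\ref{common} to $Y_1=V(f)$ and
$Y_2=\Spec R$. We get a set $Y$, defined by $q-1$ elements of $I$, such that
$Y\cap V(f)$ and $Y\cap D(m)$ are $I$-affine. By Lemma~\ref{shift}, $Y\cap V(f-m^L)$ is
$I$-affine for large $L$. On this set $V(I)$ and $V(I')$ coincide, so it is
$I'$-affine.
\end{proof}

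\begin{thm}\label{depth}
Let $m\in A$ be neither a unit nor nilpotent.
\begin{enumerate}
\item $\delta(A)\ge\min\{\delta(A/(m)),\,\delta(A_m)\}$.
\item $\delta(A/(m))\ge\min\{\delta(A),\,\delta(A_m)-1\}$.
\item $\delta(A_m)\ge\delta(A)$ and $\delta(A/(m))\ge\delta(A)-1$.
\end{enumerate}
Moreover $\delta(K)=0$, and $\delta(A[z])\ge\delta(A)+1$ for every $A\ne0$.
\end{thm}

\begin{proof}
Write $A=S/I$ with $I\ne0$ and $n=\dim S$, and lift $m$ to $S$. The ideal
$J:=(I,um-1)\subset S[u]$ presents $A_m$, so $a(J)=n-\delta(A_m)$. This is at least $1$,
since $\hgt J\ge2$. Over $S_m$ we have $J=(I,u-m^{-1})$. Proposition~\ref{cancel} gives
$a(I,S_m)\le n-1-\delta(A_m)$. Now (1) and (2) follow from
Proposition~\ref{add-remove}. The obvious inequality $a(J)\le a(I)+1$ gives the first
part of (3), and then (2) gives the second. The last assertion follows from
$a(I,S[z])\le a(I)$.
\end{proof}

We will often combine (1) and (2) as follows.
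\begin{equation}\label{iff}
\text{If }\delta(A_m)\ge t+1,\text{ then }\
\delta(A)\ge t\iff\delta(A/(m))\ge t.
\end{equation}

\section{The arithmetical depth of Stanley--Reisner rings}

For a simplicial poset $P$, write $\delta(P):=\delta(A_P)$. By \eqref{local} and
Theorem~\ref{depth}, for $x\ne\hat 0$ we have
\begin{align}
\delta(P)&\ge\min\{\delta(P-x),\ \delta(\lk x)+\rank x\},\label{attach}\\
\delta(P-x)&\ge\min\{\delta(P),\ \delta(\lk x)+\rank x-1\},\label{remove}\\
\delta(\lk x)&\ge\delta(P)-\rank x.\label{link}
\end{align}
For a cone over a simplicial complex, we have $\delta(v*\Delta)\ge\delta(\Delta)+1$.

\begin{prop}\label{PL}
PL homeomorphic simplicial complexes have the same arithmetical depth.
\end{prop}

\begin{proof}
Such complexes are connected by stellar subdivisions and their inverses
(\cite{Al}, see \cite[Theorem~4.5]{Li}). So let $\Delta'$ be the stellar subdivision of
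$\Delta$ at a face $\sigma$, with new vertex $v$. Let $L$ be the link of $\sigma$ in
$\Delta$. It is also the link in $\Delta'$ of a face with $|\sigma|$ vertices, obtained
by replacing one vertex of $\sigma$ by $v$. Set
$t:=\max\{\delta(\Delta),\delta(\Delta')\}$. By \eqref{link}, $\delta(L)\ge t-|\sigma|$.

Let $\bar\sigma$ be the full simplex on $\sigma$, and set
$\Delta^+:=\Delta\cup(v*\bar\sigma*L)$. Then $\Delta^+-v=\Delta$ and
$\Delta^+-\sigma=\Delta'$. The links of $v$ and $\sigma$ in $\Delta^+$ are
$\bar\sigma*L$ and $v*L$. So $\delta(\lk x)+\rank x\ge t+1$ for both $x=v$ and
$x=\sigma$. Now \eqref{attach} gives $\delta(\Delta^+)\ge t$, and \eqref{remove} gives
$\delta(\Delta)\ge t$ and $\delta(\Delta')\ge t$.
\end{proof}

A simplicial map is {\it non-degenerate} if it is injective on each simplex. The proof
of the next lemma is the link argument used in the theory of homological stability
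(cf.\ \cite[Theorem~2.4]{GR}).

\begin{lem}\label{extend}
Assume $h(\Delta)\ge t\ge1$. Let $\Sigma$ be a complex with $\dim\Sigma\le t-2$. Every
non-degenerate map $\gamma:\Sigma\to\Delta$ extends to a non-degenerate map
$C\to\Delta$, where $C$ is a subdivision of the cone over $\Sigma$ in which $\Sigma$ is
not subdivided.
\end{lem}

\begin{proof}
We use induction on $t$. Since $\Delta$ is $(t-2)$-connected, $\gamma$ extends
continuously to the cone. By relative simplicial approximation \cite{Ze}, it extends to
a simplicial map $\gamma:C\to\Delta$ with $C$ as required.

Call a non-empty face of $C$ {\it bad} if each of its vertices has the same image as
another of its vertices. If there is no bad face, we are done. Otherwise let $\sigma$ be
a maximal bad face, and $L$ its link in $C$. Note that $\sigma\notin\Sigma$. By
maximality, $\gamma$ maps $L$ non-degenerately to $\lk\gamma(\sigma)$. Set
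$t':=t-|\gamma(\sigma)|$. Since $|\gamma(\sigma)|<|\sigma|\le t$, we have $1\le t'<t$ and
$\dim L\le t-1-|\sigma|\le t'-2$. By induction, $\gamma|_L$ extends to a non-degenerate
map $C_L\to\lk\gamma(\sigma)$ on a subdivided cone $C_L$ over $L$. Replace
$\bar\sigma*L\subset C$ by its subdivision $\partial\bar\sigma*C_L$, and use the join of
the two maps on it. Every bad face of this join lies in $\partial\bar\sigma$. So the
number of bad faces has decreased, and we repeat.
\end{proof}

\begin{thm}\label{SR}
Every simplicial complex $\Delta$ satisfies $\delta(\Delta)\ge h(\Delta)$.
\end{thm}

\begin{proof}
We show by induction on $t\ge0$ that $h(\Delta)\ge t$ implies $\delta(\Delta)\ge t$. By
\eqref{attach}, the inequality $\delta\ge t$ is preserved when we add a single face with
at least $t$ vertices. Starting from $\{\emptyset\}$, this settles the case $t=0$.

Let $t\ge1$, and let $\Sigma$ be the $(t-2)$-skeleton of $\Delta$. Then
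$h(\Sigma)\ge t-1$, so $\delta(\Sigma)\ge t-1$. For a new vertex $v$ we get
$\delta(v*\Sigma)\ge t$. Adding the remaining faces of $\Delta$, we see that
$\Delta_1:=\Delta\cup(v*\Sigma)$ satisfies $\delta(\Delta_1)\ge t$. It remains to remove
$v$.

By Lemma~\ref{extend}, the inclusion of $\Sigma$ extends to a non-degenerate map
$\gamma:C\to\Delta$. By Proposition~\ref{PL}, $\delta(C)=\delta(v*\Sigma)\ge t$. Let
$\Lambda$ be the union of $C$ and $v*\Sigma$ along $\Sigma$. Then $\delta(\Lambda)\ge t$
by \eqref{attach}, and $\gamma$ extends to a non-degenerate map $\Lambda\to\Delta_1$
fixing $v$.

Attach a cone $w*\Lambda$ to $\Delta_1$ along $\gamma$. That is, for each
$\sigma\in\Lambda$ add an element $w*\sigma$, lying above $w*\sigma'$ and
$\gamma(\sigma')$ for all $\sigma'\subset\sigma$. Since $\gamma$ is non-degenerate, the
result is a simplicial poset $Q$. We have
$$Q-w=\Delta_1,\qquad \lk_Qw\cong\Lambda,\qquad \lk_Qv\cong w*\Sigma,\qquad
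\lk_{Q-v}w\cong C .$$
All four have arithmetical depth at least $t$. So \eqref{attach} gives $\delta(Q)\ge t$.
Applying \eqref{remove} twice, we get $\delta(Q-v)\ge t$ and $\delta((Q-v)-w)\ge t$.
Finally, $(Q-v)-w=\Delta$.
\end{proof}

\section{Homotopical depth determines the arithmetical rank up to one}

For an affine scheme $X=\Spec A$, write $\delta(X):=\delta(A)$. Closed subsets carry the
reduced structure.

\begin{dfn}\label{cell}
Let $P$ be a finite poset with $\hat0$, in which all maximal chains of $[\hat0,x]$ have
the same length $\rank x$. A reduced affine $K$-scheme $X$ is a {\it cell arrangement}
of type $P$ if the following hold.
\begin{enumerate}
\item $X$ is a union of closed subsets $X_x\cong\Af^{\rank x}$ for $x\in P$.
\item For each $x$ there is a function $m_x$ on $X$ which vanishes on $X_y$ for all
$y\not\ge x$, and satisfies $X_x\cap V(m_x)=\bigcup_{y<x}X_y$.
\item For $x<y$, the order complex of the open interval $(x,y)$ is
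$(\rank y-\rank x-3)$-connected.
\end{enumerate}
\end{dfn}

By (2), each point of $X$ lies in exactly one of the sets $X_x^\circ:=X_x\cap D(m_x)$,
and it then lies in $X_y$ if and only if $y\ge x$.

\begin{exmp}
(1) If $P$ is a simplicial poset, $\Spec A_P$ is a cell arrangement of type $P$, with
$m_x=t_x$ and $m_{\hat0}=1$.

(2) Let $X\subset\Af^n$ be a finite union of linear subspaces. Choose finitely many
linear hyperplanes, meeting only in $0$, such that each subspace is an intersection of
some of them. Let $P$ be the set of flats contained in $X$, ordered by inclusion. Let
$m_x$ be the product of the equations of the hyperplanes not containing $x$. Condition
(3) holds because the intervals are dual to geometric lattices (see \cite{Bj}).

Here $h(P)$ can be computed from the poset $\mathcal L$ of intersections of the given
subspaces, ordered by inclusion. Sending a flat to the smallest member of $\mathcal L$
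containing it is a closure operator. It retracts $P_{>x}$ onto
$\{W\in\mathcal L\mid W\supsetneq x\}$, which has a least element if
$x\notin\mathcal L$. So $h(P)$ is the largest $t$ such that $\Delta(\mathcal L_{>W})$ is
$(t-\dim W-2)$-connected for all $W\in\mathcal L$.
\end{exmp}

For the lower bound we use the following theorem of Hamm (\cite{Ha}, see also
\cite{HL}). If an analytic germ in $(\CC^N,0)$ is the zero set of $r$ holomorphic
functions, then its intersection with a small sphere is $(N-r-2)$-connected. No
assumption on the singularities is needed.

\begin{thm}\label{main}
Let $S$ be a polynomial ring in $n$ variables, and assume that $X:=V(I)$ is a cell
arrangement of type $P$. Then $\ara(I)\le n-h(P)+1$. If $\chara(K)=0$, then
$$n-h(P)\le\ara(I)\le n-h(P)+1.$$
\end{thm}

\begin{proof}
Set $t:=h(P)$. For the upper bound it suffices, by Theorem~\ref{intrinsic}, to show
$\delta(X)\ge t$.

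Let $x=x_0<x_1<\cdots<x_k$. The link of $\{x_1,\ldots,x_k\}$ in $\Delta(P_{>x})$ is the
join of $\Delta(P_{>x_k})$ and the order complexes of the intervals $(x_{i-1},x_i)$. The
join of an $(i-2)$-connected complex and a $(j-2)$-connected complex is
$(i+j-2)$-connected. So this link is $(t-\rank x-k-2)$-connected. Hence
$h(\Delta(P_{>x}))\ge t-\rank x$.

Let $\Af^P$ have coordinates $z_x$ for $x\in P$. For $T\subset P$, let
$Y(T)\subset\Af^P$ be the union of the coordinate subspaces spanned by the chains of
$T$. Set $Y_x:=Y(P_{>x})$. By Theorem~\ref{SR},
\begin{equation}\label{Yx}
\delta(Y_x)\ge t-\rank x.
\end{equation}
For a non-empty order ideal $Q\subset P$, set
$$X(Q):=\bigcup_{y\in Q}X_y\times Y(P_{>y}\setminus Q)\ \subset\ X\times\Af^P.$$
Then $X(P)\cong X$ and $X(\{\hat0\})\cong Y_{\hat0}$. We show $\delta(X(Q))\ge t$ by
induction on $\#Q$. Let $x\ne\hat0$ be maximal in $Q$, and set
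$$X^+:=X(Q)\cup(X_x\times Y_x\times\Af^1),$$
where $\Af^1$ is the $z_x$-axis. Condition (2) of Definition~\ref{cell} gives
\begin{align*}
X^+\cap V(z_x)&=X(Q), & X^+\cap D(z_x)&=X_x\times Y_x\times(\Af^1\setminus0),\\
X^+\cap V(m_x)&=X(Q\setminus\{x\}), & X^+\cap D(m_x)&=X_x^\circ\times Y_x\times\Af^1 .
\end{align*}
Both sets on the right are principal open subsets of $Y_x\times\Af^{\rank x+1}$. They
have arithmetical depth at least $t+1$, by \eqref{Yx} and Theorem~\ref{depth}. Applying
\eqref{iff} to $m_x$ and then to $z_x$, we get $\delta(X^+)\ge t$ and
$\delta(X(Q))\ge t$.

Now let $\chara(K)=0$ and $r:=\ara(I)$. All data are defined over a finitely generated
field, so we may assume that $K=\CC$ and that $X$ is defined by $r$ equations. Fix
$x\in P$, and set $k:=\rank x$. Choose a point of $X_x^\circ$ and an affine subspace $E$
of codimension $k$ through it, transversal to $X_x$. Let $M$ be the intersection of
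$X\cap E$ with a small sphere around this point. By Hamm's theorem, $M$ is
$(n-r-k-2)$-connected. It is the union of the sets $M_y:=M\cap X_y$ for $y>x$, and $M_y$
is a sphere of dimension $2(\rank y-k)-1$.

Triangulate $M$ so that all $M_y$ are subcomplexes. Send each simplex to the least $y$
such that $M_y$ contains it. This defines a map $\alpha:M\to\Delta(P_{>x})$ on the
barycentric subdivision, which carries $M_y$ into the cone $\Delta((x,y])$. A simplex of
$\Delta(P_{>x})$ with top element $y$ has dimension less than $\rank y-k$. So, by
induction on skeleta, there is a map $\beta:\Delta(P_{>x})\to M$ carrying each such
simplex into $M_y$. Both $\alpha\beta$ and the identity carry such a simplex into
$\Delta((x,y])$. Hence they are homotopic by the carrier lemma (\cite{Bj}). Therefore
$\Delta(P_{>x})$ is $(n-r-k-2)$-connected. As $x$ was arbitrary, $n-r\le h(P)$.
\end{proof}

A simplicial poset $P$ is {\it homotopy Cohen--Macaulay} if $h(P)=\dim A_P$ (cf.\
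\cite{Qu}). Pure shellable and constructible complexes have this property (see
\cite{Bj}), and so do PL spheres and balls.

\begin{cor}\label{HCM}
If $P$ is a homotopy Cohen--Macaulay simplicial poset and $A_P\cong S/I$, then
$\hgt(I)\le\ara(I)\le\hgt(I)+1$ over any field.
\end{cor}

\begin{proof}
This follows from Krull's height theorem and Theorem~\ref{main}.
\end{proof}

\begin{cor}
Let $I_\Delta\subset S$ be a Stanley--Reisner ideal with $\chara(K)=0$, and let $p$ be
the maximum of $\pd K'[\Delta]$ over all fields $K'$. Assume that no connected link of
$\Delta$, including $\Delta$ itself, has a non-trivial perfect fundamental group. Then
$p\le\ara(I_\Delta)\le p+1$.
\end{cor}

\begin{proof}
By the Hurewicz theorem, the connectivity of each link is detected by its homology over
fields. Hochster's formula gives $h(\Delta)=\min_{K'}\depth K'[\Delta]=n-p$.
\end{proof}

By Theorem~\ref{intrinsic} and Proposition~\ref{PL}, the numbers $n-\ara(I_\Delta)$ of
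two PL homeomorphic complexes differ by at most one, over any field. Homeomorphism is
not enough.

\begin{exmp}\label{sphere}
For $d\ge5$, take a PL homology $(d-2)$-sphere which is not simply connected
(\cite{Ke}), and let $\Delta$ be its double suspension. Then $\Delta$ is homeomorphic to
the $d$-sphere (\cite{Ca}). The homology sphere is the link of an edge, so
$h(\Delta)\le4$. Thus $n-\ara(I_\Delta)\le4$ in characteristic zero. For the boundary of
the $(d+1)$-simplex this number is $d+1$. The two face rings have the same depth and the
same Lyubeznik numbers.
\end{exmp}

\begin{rem}
We know of no cell arrangement with $\ara(I)=n-h(P)+1$. We also do not know whether the
lower bound in Theorem~\ref{main} holds in positive characteristic.
\end{rem}

\end{document}
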